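\documentclass[reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\Mah}{\operatorname{Mah}}

\begin{document}

\title[Small values of integer polynomials]{Small values of integer polynomials on the unit circle: a sumset approach}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every complex number $z$ outside a set of Hausdorff dimension zero satisfies $|P(z)|\geq (2H)^{-C(z)n}$ for all nonzero integer polynomials $P$ of degree at most $n$ and height at most $H$. This is optimal up to the value of $C(z)$, and removes the term $n\log n$ from the exponent in the classical metric transcendence measures. As a consequence, we settle the case of parameters on the unit circle, which was left open in Varj\'u's theorem on Diophantine pairs of affine maps. The main step is to count the locations at which such polynomials can have a tight cluster of roots. We do this by showing that too many locations would give rise to too many distinct sums of polynomials.
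\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

How small can an integer polynomial of large degree and small coefficients be at a given point? We answer this question, up to a constant in the exponent, at all points outside a set of Hausdorff dimension zero. The principal case is that of points on the unit circle $\T:=\{z\in\C:|z|=1\}$.

Throughout, $\log$ is the logarithm to base $2$ and $\dim$ is Hausdorff dimension. We write $\|P\|_1$ for the sum of the absolute values of the coefficients of $P$. For $n,h\in\N=\{1,2,\dots\}$, let
\begin{equation*}
\cP(n,h):=\big\{P\in\Z[t]\setminus\{0\}:\deg P\leq n,\ \|P\|_1\leq 2^h(n+1)\big\}.
\end{equation*}
This set contains all nonzero integer polynomials of degree at most $n$ and height at most $2^h$. For $w>0$, let $\cW(w)$ be the set of $z\in\C\setminus\{0\}$ such that, for infinitely many pairs $(n,h)$, the inequality
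\begin{equation*}
|P(z)|<2^{-wnh}\min\{1,|z|\}^n
\end{equation*}
has a solution $P\in\cP(n,h)$. The last factor discounts the trivial smallness of $z^n$ inside the unit disc.

\begin{theorem}\label{thm main}
For all $w\geq4$, we have
\begin{equation}\label{eq main dim}
\frac{2}{2w+1}\leq\dim\big(\cW(w)\cap\T\big)\leq\dim\cW(w)\ll\frac{\log w}{w}.
\end{equation}
Further, there is a set $\cE\subset\C$ with $\dim\cE=0$ such that every $z\in\C\setminus\cE$ admits a constant $C(z)$ for which
\begin{equation}\label{eq main lb}
|P(z)|\geq2^{-C(z)nh}\qquad\textrm{for all $n,h\in\N$ and all $P\in\cP(n,h)$.}
\end{equation}
\end{theorem}

The notation $A\ll B$ means that $A\leq CB$ for an \textit{absolute} constant $C$.

The case $h=1$ has an application to groups. A pair of invertible matrices $g_1,g_2$ is called \textit{Diophantine} if there is some $A>1$ such that every product of $l$ factors from $\{g_1^{\pm1},g_2^{\pm1}\}$ either equals the identity or lies at distance at least $A^{-l}$ from it. Consider
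\begin{equation}\label{eq pair}
g_1=\begin{pmatrix}z&0\\0&1\end{pmatrix},\qquad g_2=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\end{equation}
These represent affine maps of the complex line. For $z\in\T$ they are a rotation and a translation of the Euclidean plane.

\begin{corollary}\label{cor group}
The set of $z\in\C\setminus\{0\}$ for which the pair \eqref{eq pair} is not Diophantine has Hausdorff dimension zero. In particular, the rotation by $\theta$ and a unit translation form a Diophantine pair for all $\theta$ outside a set of dimension zero.
\end{corollary}

\subsection{Background}

The Diophantine property was introduced by Gamburd--Jakobson--Sarnak \cite{GJS} in their work on spectral gaps. It is conjectured to hold for almost every pair in $SU(2)$, where Kaloshin--Rodnianski \cite{KR} proved a weaker statement with $A^{-l^2}$ in place of $A^{-l}$. Nilpotent groups were treated by Aka--Breuillard--Rosenzweig--de Saxc\'e \cite{ABRS}.

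The closest earlier result is due to Varj\'u \cite[Theorem 1]{Varju}. He proved Corollary~\ref{cor group} for $|z|\neq1$, and left the unit circle open. There is a real difference between the two cases. If $|z|\neq0,1$, then by Jensen's formula a polynomial with bounded integer coefficients has boundedly many roots near $z$. On the circle this fails: a polynomial of degree $n$ with coefficients in $\{-1,0,1\}$ can vanish at $1$ to order at least a constant multiple of $\sqrt{n/\log n}$ (see \cite{BEK}). A cluster of $m$ roots inflates the set $\{|P|<\varepsilon\}$ to diameter about $\varepsilon^{1/m}$. When $m$ is unbounded, this defeats a union bound over the exponentially many polynomials. Values of integer polynomials on $\T$ also arise in the study of random planar isometries \cite{DH}.

For polynomials of fixed degree, the metric theory goes back to Sprind\v{z}uk \cite{Sprindzuk}. The dimension of the exceptional sets on the real line was estimated by Baker--Schmidt \cite{BS} and determined by Bernik \cite{Bernik}. Bounds which are uniform in the degree were developed by Chudnovsky \cite{Chudnovsky}, Amou \cite{Amou} and Amou--Bugeaud \cite{AB}; see also \cite[Chapter 8]{Bugeaud}. For Lebesgue almost every $z$, they take the form
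\begin{equation}\label{eq classical}
\log|P(z)|\geq-C(z)\,(n\log 2H+n\log n),
\end{equation}
where $n$ and $H$ bound the degree and height of $P$. The term $n\log n$ dominates when the height is small, and it prevents \eqref{eq classical} from giving the Diophantine property. Theorem~\ref{thm main} removes this term. Since its exceptional set has dimension zero, the conclusion holds at almost every point of any smooth curve, and not only at almost every point of the plane.

\subsection{Sharpness and conjectural bounds}

Let $z\in\T$. The $(H+1)^{n+1}$ polynomials of degree at most $n$ with coefficients in $\{0,\dots,H\}$ take values at $z$ in a disc of radius $(n+1)H$. By the pigeonhole principle, some nonzero $P$ of degree at most $n$ and height at most $H$ satisfies
\begin{equation*}
|P(z)|\ll nH(H+1)^{-(n+1)/2}.
\end{equation*}
Thus the exponent in \eqref{eq main lb} has the correct order. Moreover, $\cE$ cannot be countable, because the $z\in\T$ with $|z^n-1|<2^{-n^2}$ for infinitely many $n$ form a dense $G_\delta$ subset of $\T$.

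The bounds in \eqref{eq main dim} differ by a factor of order $\log w$. We expect that $\dim\cW(w)\ll1/w$, but we do not prove this.

\subsection{Proof outline and structure of the paper}

We sort small values according to the number of roots which cause them. Put $\tau:=nh$. In Section~\ref{sec reduction} we show that if $|z|\geq 1$ and $|P(z)|<2^{-w\tau}$, then for some $m$ the polynomial $P$ has $m$ roots within distance $2^{-v}$ of $z$, where $v$ is of order $w\tau m^{-5/4}$. The location of $z$ is therefore less well determined when $m$ is large. To compensate, we must show that clusters of $m$ roots occur in few places. The same kind of trade-off, in which a weak estimate for the degenerate integer vectors is offset by a count of those vectors, is used for oscillatory integrals in \cite{HS}.

In Section~\ref{sec resultant} we count clusters using resultants. This follows the classical method of Gelfond \cite{Gelfond}, which also underlies \cite{Bernik, Chudnovsky}. It loses a factor $\log\tau$ in the exponent, and so suffices only when $m$ exceeds a power of $\log\tau$.

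The remaining values of $m$ are treated in Section~\ref{sec sumset}, which contains the main argument. On suitable scales, a polynomial with a cluster at $y$ resembles a multiple of a pure power $(t-y)^\mu$, with $\mu$ comparable to $m$. A sum of about $m$ such powers determines their centres. Furthermore, powers whose centres approach a common point at different scales have very different sizes near that point, so they do not interfere with each other. Starting from $2^K$ cluster locations, we use these two facts to construct $2^{cm^2K}$ distinct sums. The number of summands is bounded in terms of $m$ and $w$ alone. Hence the sums still have small coefficients, and comparison with the total number of such polynomials bounds $K$ with no loss of $\log n$.

The estimates are combined in Section~\ref{sec proof}.

\section{Initial reductions}\label{sec reduction}

\subsection{Conventions}

The map $P(t)\mapsto t^nP(1/t)$ preserves $\cP(n,h)$, so $\cW(w)$ is invariant under $z\mapsto1/z$. For the upper bound in \eqref{eq main dim}, it is therefore enough to consider $|z|\geq1$. We may also restrict $z$ to a single dyadic square $Q_0$ of side $1$. Dyadic squares are half-open, the discs $B(z,r)$ are closed, and roots are counted with multiplicity.

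We fix $Q_0$ and $w\geq4$. Given $(n,h)$, put
\begin{equation*}
\tau:=nh,\qquad\lambda:=h+\log(2n).
\end{equation*}
We say that $\tau$ is \textit{large} if it exceeds a suitable threshold depending only on $w$ and $Q_0$. For $P\in\cP(n,h)$ and $\tau\geq2$, we have
\begin{equation}\label{eq lambda}
\|P\|_1\leq2^\lambda\qquad\textrm{and}\qquad n\lambda\leq3\tau\log\tau.
\end{equation}
The leading coefficient of $P$ is denoted by $\lead P$, and its Mahler measure by
\begin{equation*}
\Mah(P):=|\lead P|\prod_{P(\alpha)=0}\max\{1,|\alpha|\}.
\end{equation*}
The Mahler measure is multiplicative, and $1\leq\Mah(P)\leq\|P\|_1$ for all nonzero $P\in\Z[t]$.

\begin{lemma}\label{lem count}
For $L\in\N$, at most $(11L)^{n+1}$ polynomials $F\in\Z[t]$ satisfy $\deg F\leq n$ and $\|F\|_1\leq L(n+1)$.
\end{lemma}

\begin{proof}
There are $\binom{(L+1)(n+1)}{n+1}\leq(2eL)^{n+1}$ choices for the absolute values of the coefficients, and at most $2^{n+1}$ choices of signs.
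\end{proof}

\subsection{From small values to clusters of roots}

For integers $m\geq1$ and $v\geq0$, define the \textit{cluster set}
\begin{equation*}
\cC(m,v):=\big\{z\in Q_0:\textrm{some $P\in\cP(n,h)$ has at least $m$ roots in $B(z,2^{-v})$}\big\}.
\end{equation*}
Let $N(m,v)$ be the number of dyadic squares of side $2^{-v}$ which meet $\cC(m,v)$. The dependence on $(n,h)$ is suppressed. Set
\begin{equation*}
v_m:=\big\lfloor w\tau m^{-5/4}/16\big\rfloor.
\end{equation*}

We use the Erd\H{o}s--Tur\'an theorem \cite{ET} in the following form. Let $F\in\Z[t]$ have degree $d\geq1$ and $F(0)\neq0$. Then a closed sector with vertex $0$ and opening $\theta$ contains at most
\begin{equation}\label{eq ET}
\frac{\theta d}{2\pi}+16\sqrt{d\log\|F\|_1}
\end{equation}
roots of $F$.

\begin{lemma}\label{lem cluster}
Let $\tau$ be large, and let $z\in Q_0$ satisfy $|z|\geq1$. If $|P(z)|<2^{-w\tau}$ for some $P\in\cP(n,h)$, then $z\in\cC(m,v_m)$ for some power of two $m$ with $1\leq m\leq\tau^{2/3}$.
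\end{lemma}

\begin{proof}
List the roots $\alpha_1,\alpha_2,\dots$ of $P$ in order of increasing distance from $z$. Put $\rho_m:=\max\{0,-\log|z-\alpha_m|\}\in[0,\infty]$, and $\rho_m:=0$ for $m>\deg P$. Since $|\lead P|\geq1$, we have $\sum_m\rho_m>w\tau$.

Suppose that $m>\tau^{2/3}$ and $r:=|z-\alpha_m|<1$. The disc $B(z,r)$ avoids $0$ and lies in a sector of opening $\pi r$. Remove any factor of $t$ from $P$ and apply \eqref{eq ET} and \eqref{eq lambda}. This gives
\begin{equation*}
m\leq\frac{nr}{2}+16\sqrt{3\tau\log\tau}\leq\frac{nr}{2}+\frac m2,
\end{equation*}
so $\rho_m\leq\log(n/m)$. The indices $m>\tau^{2/3}$ therefore contribute at most $\log(n^n/n!)\leq2\tau$ to $\sum_m\rho_m$. As $\rho_m$ is nonincreasing and $w\geq4$, we obtain
\begin{equation*}
\sum_{\substack{1\leq m\leq\tau^{2/3}\\m\ \mathrm{dyadic}}}m\rho_m\geq\sum_{1\leq m\leq\tau^{2/3}}\rho_m\geq\frac{w\tau}{2}.
\end{equation*}
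Since $\sum_{k\geq0}2^{-k/4}<8$, some term on the left has $\rho_m\geq w\tau m^{-5/4}/16$.
\end{proof}

It remains to count the locations of clusters. The next proposition is proved in \S\ref{ss cluster proof}.

\begin{proposition}\label{prop key}
Let $\tau$ be large. For every power of two $m\geq1$ and every integer $0\leq v\leq w\tau$, we have
\begin{equation}\label{eq key}
\log N(m,v)\ll m^{-3/2}\tau\log w+\log\tau.
\end{equation}
\end{proposition}

\section{Resultant estimates for large clusters}\label{sec resultant}

\begin{lemma}\label{lem resultant}
For $\tau\geq2$ and all integers $m\geq1$ and $v\geq0$, we have
\begin{equation*}
\log N(m,v)\ll m^{-2}\tau\log\tau+\log\tau.
\end{equation*}
\end{lemma}

\begin{proof}
Let $u:=\lceil4n\lambda m^{-2}+2\log(32n)\rceil$. By \eqref{eq lambda}, it suffices to show that $N(m,v)\leq9n\,4^u$. This is clear if $v\leq u$, so assume $v>u$.

Let $S$ be a dyadic square of side $2^{-u}$ which meets $\cC(m,v)$. Fix a point $z_S\in S$ and a polynomial $P_S\in\cP(n,h)$ with at least $m$ roots in $B(z_S,2^{-v})$. We claim that every $z\in S\cap\cC(m,v)$ lies within $2^{-v}$ of a root of $P_S$. The lemma follows from this claim, since a disc of radius $2^{-v}$ meets at most nine dyadic squares of side $2^{-v}$.

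Given such a $z$, choose $P\in\cP(n,h)$ with at least $m$ roots in $B(z,2^{-v})$. Write $P=c\prod_iF_i$, where $c\in\Z$ and the $F_i\in\Z[t]$ are irreducible and nonconstant, with repetitions allowed. Then
\begin{equation*}
\sum_i\big(\lambda\deg F_i+n\log\Mah(F_i)\big)\leq2n\lambda.
\end{equation*}
Hence there is a factor $F=F_i$ whose number $k$ of roots in $B(z,2^{-v})$ satisfies
\begin{equation}\label{eq factor}
k\geq\frac{m}{2n\lambda}\big(\lambda\deg F+n\log\Mah(F)\big)>0.
\end{equation}
It is enough to prove that $F$ divides $P_S$.

Every root $\alpha$ of $F$ satisfies $|P_S(\alpha)|\leq2^\lambda\max\{1,|\alpha|\}^n$. If $\alpha\in B(z,2^{-v})$, then we can do better, since $P_S$ has $m$ roots within distance $\delta:=4\cdot2^{-u}\leq1/(2n)$ of $\alpha$. Divide $P_S$ by the corresponding $m$ linear factors and apply the maximum principle on $B(\alpha,1/n)$. This gives
\begin{equation*}
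|P_S(\alpha)|\leq e\,(2n\delta)^m\,2^\lambda\max\{1,|\alpha|\}^n\leq2^{-um/2}\,2^\lambda\max\{1,|\alpha|\}^n,
\end{equation*}
where we used $2^{u/2}\geq32n$. If $F$ does not divide $P_S$, then their resultant is a nonzero integer, and so
\begin{equation*}
1\leq|\lead F|^n\prod_{F(\alpha)=0}|P_S(\alpha)|\leq2^{-kum/2}\,2^{\lambda\deg F}\Mah(F)^n.
\end{equation*}
By \eqref{eq factor}, this forces $u\leq4n\lambda m^{-2}$, contrary to the choice of $u$.
\end{proof}

\section{Sumset estimates for small clusters}\label{sec sumset}

Let $M$ be the least power of two with $M\geq(\log\tau)^2$. We use the scales
\begin{equation*}
r_\ell:=2^{-g\ell},\qquad\textrm{where}\quad g:=\lceil\tau^{1/2}\rceil.
\end{equation*}
The integers $\ell\geq0$ are called \textit{levels}, and an \textit{$\ell$-square} is a dyadic square of side $r_\ell$. The next proposition counts clusters over a range of levels on which their size changes by at most a factor of two.

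\begin{proposition}\label{prop sumset}
Let $\tau$ be large and let $m$ be a power of two with $8\leq m\leq M$. Let $a<b$ be levels with $gb\leq w\tau$. Suppose that $E\subset Q_0$ lies in a single $a$-square and has at most one point in each $b$-square. Suppose also that for each $x\in E$ there is some $P_x\in\cP(n,h)$ with at least $m$ roots in $B(x,r_b)$ and at most $2m$ roots in $B(x,r_a)$. Then
\begin{equation*}
\log\#E\ll\frac{(\log m)^2}{m^2}\,\tau\log w.
\end{equation*}
\end{proposition}

The proof occupies the rest of this section. We put $K:=\log\#E$, and we may assume that
\begin{equation}\label{eq K large}
K\geq\tau/m^2.
\end{equation}

\subsection{Passing to a regular subset}

For $x\in E$ and $a\leq\ell\leq b$, define
\begin{equation*}
A_\ell(x):=|\lead P_x|\prod_{P_x(\alpha)=0}\max\{|x-\alpha|,r_\ell\}.
\end{equation*}
The following regularisation is of a standard type; compare \cite{Bourgain}.

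\begin{lemma}\label{lem regular}
There is a nonempty set $E'\subseteq E$ with the following properties for all $a\leq\ell\leq b$.
\begin{enumerate}[i)]
\item The number $\mu_\ell$ of roots of $P_x$ in $B(x,r_\ell)$ is the same for all $x\in E'$.
\item There is some $A_\ell>0$ such that $A_\ell\leq A_\ell(x)<2A_\ell$ for all $x\in E'$.
\item Points of $E'$ in distinct $\ell$-squares are at distance at least $r_\ell$.
\item If $\ell<b$, then each $\ell$-square which meets $E'$ contains exactly $2^{\beta_\ell}$ of the $(\ell+1)$-squares which meet $E'$, where $\beta_\ell\in\{0,\dots,2g\}$.
\end{enumerate}
Furthermore, $\sum_{a\leq\ell<b}\beta_\ell\geq3K/4$.
\end{lemma}

\begin{proof}
We have $r_b^n\leq A_\ell(x)\leq(1+|x|)^n\Mah(P_x)$. For large $\tau$, the integer $\lfloor\log A_\ell(x)\rfloor$ therefore takes at most $\tau^3$ values. For each $x$ and $\ell$, record this integer, the number of roots of $P_x$ in $B(x,r_\ell)$, and the parities of the two integer coordinates of the $\ell$-square containing $x$. There are at most $\tau^4$ possible records per level. Keep a largest set of points whose records agree at every level. This ensures i), ii) and iii).

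Next, treat the levels $\ell=b-1,\dots,a$ in turn. When level $\ell$ is reached, all surviving $(\ell+1)$-squares contain the same number of points. Classify the surviving $\ell$-squares by the integer part of the logarithm of their number of surviving $(\ell+1)$-squares. Keep the class containing the most points, and call its label $\beta_\ell$. In each $\ell$-square of that class, keep exactly $2^{\beta_\ell}$ of the $(\ell+1)$-squares. This loses a factor of at most $2(2g+1)$ and preserves iv) at the levels already treated.

There are at most $2w\tau^{1/2}$ levels, so the resulting set satisfies
\begin{equation*}
\sum_{a\leq\ell<b}\beta_\ell=\log\#E'\geq K-O(w\tau^{1/2}\log\tau).
\end{equation*}
By \eqref{eq K large} and $m\leq2(\log\tau)^2$, the right-hand side is at least $3K/4$ for large $\tau$.
\end{proof}

We call $\beta_\ell$ the \textit{weight} of the level $\ell$. The sequence $\mu_\ell$ is nonincreasing with values in $[m,2m]$, so it changes value at most $m$ times.

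\subsection{Selecting the levels}

The weight may be very unevenly distributed among the levels. The next lemma finds a window length $D$ for which it is well spread.

\begin{lemma}\label{lem levels}
There are an integer $D\geq\tau^{1/4}$ and levels $\ell_1<\dots<\ell_J$ of positive weight such that:
\begin{enumerate}[i)]
\item each interval $[\ell_j-4D,\ell_j+4D]$ lies in $[a,b]$, and $\mu_\ell$ is constant on it;
\item $\ell_{j+1}-\ell_j\geq48D/m^2$ for $1\leq j<J$;
\item $\log J\ll(\log m)^2\log w$;
\item $m^2K\ll\sum_{j=1}^J\sum_{\ell_j<\ell\leq\ell_j+D}\beta_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_0$ be the largest power of two with $gD_0\leq K/(100m)$. By \eqref{eq K large}, we have $gD_0\geq\tau/(200m^3)$. Set
\begin{equation*}
k_0:=\lceil\log(16wm^2)\rceil,\qquad D_k:=D_0m^{-2k}\quad\textrm{for $0\leq k\leq k_0$.}
\end{equation*}
Then
\begin{equation}\label{eq depth}
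\log(m^{2k_0})\ll(\log m)^2\log w\ll(\log\log\tau)^2\log w.
\end{equation}
For large $\tau$, each $D_k$ is therefore a power of two with $D_k\geq\tau^{1/4}$.

A \textit{block} is a set of the form $[iD_0,(i+1)D_0)\cap\Z$ with $i\in\Z$. Call a block \textit{good} if all integers within distance $4D_0$ of it lie in $[a,b]$ and have the same value of $\mu_\ell$. A level in $[a,b)$ which is not in a good block lies at distance less than $5D_0$ from $a$, from $b$, or from a level where $\mu_\ell$ changes. The total weight of such levels is at most
\begin{equation*}
10D_0(m+2)\cdot2g\leq25mgD_0\leq K/4.
\end{equation*}
Hence the good blocks have total weight $K_0\geq K/2$. Their number is at most $b/D_0\leq200wm^3$.

A \textit{$k$-interval} is a set $[iD_k,(i+1)D_k)\cap\Z$ contained in a good block. We call it \textit{occupied} if it has positive weight. Let $G$ be the set of levels of positive weight in good blocks. For $\ell\in G$ and $1\leq k\leq k_0$, list from left to right the occupied $k$-intervals inside the $(k-1)$-interval containing $\ell$. Let $\iota_k(\ell)\geq1$ be the position in this list of the one containing $\ell$. We claim that
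\begin{equation}\label{eq spread}
\sum_{\ell\in G}\beta_\ell\,\iota_k(\ell)>\frac{m^2K_0}{12}\qquad\textrm{for some $1\leq k\leq k_0$.}
\end{equation}

Suppose not. By Markov's inequality, the levels $\ell\in G$ with $\sum_k\iota_k(\ell)\leq k_0m^2/6$ then have total weight at least $K_0/2\geq K/4$. The number of $k_0$-tuples of positive integers with sum at most $k_0m^2/6$ is
\begin{equation*}
\binom{\lfloor k_0m^2/6\rfloor}{k_0}\leq\Big(\frac{em^2}{6}\Big)^{k_0}\leq\Big(\frac{m^2}{2}\Big)^{k_0}.
\end{equation*}
The block of $\ell$ and the tuple $(\iota_k(\ell))_k$ together determine the $k_0$-interval of $\ell$, which has weight at most $2gD_{k_0}$. Consequently,
\begin{equation*}
\frac K4\leq\frac{b}{D_0}\Big(\frac{m^2}{2}\Big)^{k_0}2gD_{k_0}=2gb\,2^{-k_0}\leq\frac{\tau}{8m^2}.
\end{equation*}
This contradicts \eqref{eq K large}, and so \eqref{eq spread} holds.

Fix $k$ as in \eqref{eq spread} and put $D:=D_{k-1}$. In each occupied $k$-interval $I$, choose a level $\ell(I)$ of positive weight. A given $\ell\in G$ satisfies $\ell(I)<\ell\leq\ell(I)+D$ for at least $\iota_k(\ell)-1$ of the intervals $I$. Since $m\geq8$, it follows that
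\begin{equation*}
\sum_I\ \sum_{\ell(I)<\ell\leq\ell(I)+D}\beta_\ell\geq\Big(\frac{m^2}{12}-1\Big)K_0\geq\frac{m^2K}{32}.
\end{equation*}
Split the intervals $I=[iD_k,(i+1)D_k)\cap\Z$ according to $i$ modulo $49$, and keep a class which contributes most to this sum. Let $\ell_1<\dots<\ell_J$ be the corresponding levels $\ell(I)$. Then ii) and iv) hold. Property i) holds because the $\ell_j$ lie in good blocks and $D\leq D_0$. Finally, $J\leq200wm^3\cdot m^{2k_0}$, so iii) follows from \eqref{eq depth}.
\end{proof}

\subsection{Distinct sums}

Fix a point $x_0\in E'$. Since $\beta_{\ell_j}>0$, the $\ell_j$-square of $x_0$ contains an $(\ell_j+1)$-square $S_j$ which meets $E'$ and does not contain $x_0$. Form a set $Y_j\subseteq E'\cap S_j$ by taking one point from each $(\ell_j+D+1)$-square which meets $E'\cap S_j$. By Lemma~\ref{lem regular} iv),
\begin{equation}\label{eq Y size}
\log\#Y_j=\sum_{\ell_j<\ell\leq\ell_j+D}\beta_\ell.
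\end{equation}
The proof of the next lemma uses an annihilating polynomial, as in the classical method of Prony and Sylvester for sums of powers.

\begin{lemma}\label{lem injective}
The map $(y_1,\dots,y_J)\mapsto P_{y_1}+\dots+P_{y_J}$ is injective on $Y_1\times\dots\times Y_J$.
\end{lemma}

\begin{proof}
Suppose that two distinct tuples $(y_i)$ and $(y_i')$ have the same image. Let $j$ be the first index at which they differ, so that
\begin{equation}\label{eq relation}
\sum_{i=j}^J\big(P_{y_i}-P_{y_i'}\big)=0.
\end{equation}
Write $r:=r_{\ell_j}$, $\mu:=\mu_{\ell_j}$, $A:=A_{\ell_j}$ and $\varepsilon:=2^{-gD}$. Note that $\log(1/\varepsilon)\geq\tau^{3/4}$.\medskip

\noindent\textit{Step 1: rescaling.} Put $\zeta(y):=(y-x_0)/r$, and abbreviate $\zeta_i:=\zeta(y_i)$ and $\zeta_i':=\zeta(y_i')$. The set $Y_i$ lies in the $\ell_i$-square of $x_0$, so
\begin{equation}\label{eq zeta upper}
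|\zeta_i|,\,|\zeta_i'|\leq2\cdot2^{-g(\ell_i-\ell_j)}\leq2\qquad\textrm{for $i\geq j$.}
\end{equation}
For $i>j$, the set $Y_i$ lies in the $(\ell_j+1)$-square of $x_0$, while $y_j$ does not. Also, $y_j$ and $y_j'$ lie in distinct $(\ell_j+D+1)$-squares. Thus Lemma~\ref{lem regular} iii) gives
\begin{equation}\label{eq zeta lower}
|\zeta_j|,\ |\zeta_j-\zeta_i|,\ |\zeta_j-\zeta_i'|\geq2^{-g}\quad\textrm{for $i>j$},\qquad|\zeta_j-\zeta_j'|\geq2^{-g}\varepsilon.
\end{equation}

\noindent\textit{Step 2: approximation by pure powers.} Let $y\in Y_i$ with $i\geq j$, and write $\zeta=\zeta(y)$. By Lemma~\ref{lem levels} i), the polynomial $P_y$ has $\mu$ roots $\alpha$ with $|y-\alpha|\leq r\varepsilon^4$, and all of its other roots satisfy $|y-\alpha|>r\varepsilon^{-4}$. Call these the near and far roots. Then
\begin{equation*}
F_y(Z):=P_y(x_0+rZ)=c_y\prod_{\alpha\ \mathrm{near}}\Big(Z-\zeta+\frac{y-\alpha}{r}\Big)\prod_{\alpha\ \mathrm{far}}\Big(1+\frac{r(Z-\zeta)}{y-\alpha}\Big),
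\end{equation*}
where $|c_y|=A_{\ell_j}(y)\in[A,2A)$. If $|Z|\leq1$, then $|Z-\zeta|\leq3$. The first product therefore has modulus at most $4^\mu$ and differs from $(Z-\zeta)^\mu$ by at most $4^\mu\varepsilon^4$. The second differs from $1$ by at most $(1+3\varepsilon^4)^n-1\leq6n\varepsilon^4$. For large $\tau$ we have $7n4^\mu\leq1/\varepsilon$, and hence
\begin{equation}\label{eq pure power}
\big|F_y(Z)-c_y(Z-\zeta(y))^\mu\big|\leq2A\varepsilon^3\qquad\textrm{for $|Z|\leq1$.}
\end{equation}

\noindent\textit{Step 3: isolating one term.} Let $p:=m/4$ and define
\begin{equation*}
q(Z)=\sum_sq_sZ^s:=Z^p\,(Z-\zeta_j')\prod_{j<i\leq\min\{j+p,J\}}(Z-\zeta_i)(Z-\zeta_i').
\end{equation*}
Then $\deg q\leq3p+1\leq m\leq\mu$ and $\|q\|_1\leq4^m$. By \eqref{eq zeta lower},
\begin{equation}\label{eq q large}
|q(\zeta_j)|\geq2^{-gm}\varepsilon.
\end{equation}
The polynomial $q$ vanishes at $\zeta_j'$, and at $\zeta_i$ and $\zeta_i'$ for $j<i\leq j+p$. If $i>j+p$, then Lemma~\ref{lem levels} ii) gives $p(\ell_i-\ell_j)\geq48p^2D/m^2=3D$. By \eqref{eq zeta upper}, we conclude that
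\begin{equation}\label{eq q small}
|q(\zeta_i)|,\ |q(\zeta_i')|\leq2^p\varepsilon^3\,4^{2p+1}\leq4^m\varepsilon^3\qquad\textrm{for all $i>j$.}
\end{equation}

For a polynomial $F(Z)=\sum_sf_sZ^s$ of any degree, set
\begin{equation*}
\Lambda(F):=\sum_{s=0}^\mu(-1)^s\binom{\mu}{s}^{-1}q_s\,f_{\mu-s}.
\end{equation*}
The binomial theorem shows that $\Lambda\big((Z-\zeta)^\mu\big)=q(\zeta)$ for all $\zeta\in\C$. Cauchy's inequalities show that $|\Lambda(F)|\leq4^m\sup_{|Z|\leq1}|F(Z)|$. Thus \eqref{eq pure power} implies
\begin{equation*}
\big|\Lambda(F_y)-c_y\,q(\zeta(y))\big|\leq2A\,4^m\varepsilon^3.
\end{equation*}
Now substitute $t=x_0+rZ$ in \eqref{eq relation} and apply $\Lambda$. There are at most $2J$ terms. Using \eqref{eq q large}, \eqref{eq q small} and $q(\zeta_j')=0$, we obtain
\begin{equation*}
A\,2^{-gm}\varepsilon\leq|c_{y_j}q(\zeta_j)|\leq8JA\,4^m\varepsilon^3.
\end{equation*}
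It follows that $2gD\leq gm+2m+\log(8J)$. This is false for large $\tau$, because $D\geq\tau^{1/4}$, $m\leq2(\log\tau)^2$ and $J\leq b\leq w\tau$.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop sumset})]
Each sum $F=P_{y_1}+\dots+P_{y_J}$ is an integer polynomial of degree at most $n$ with $\|F\|_1\leq J2^h(n+1)$. Combining Lemma~\ref{lem levels} iv), \eqref{eq Y size}, Lemma~\ref{lem injective} and Lemma~\ref{lem count}, we find that
\begin{equation*}
m^2K\ll\sum_{j=1}^J\log\#Y_j\leq(n+1)\log(11J2^h)\ll\tau(1+\log J).
\end{equation*}
The proposition now follows from Lemma~\ref{lem levels} iii).
\end{proof}

\section{Proof of Theorem~\ref{thm main}}\label{sec proof}

\subsection{Counting clusters}\label{ss cluster proof}

\begin{proof}[Proof (of Proposition~\ref{prop key})]
If $m\geq M$, then $\log\tau\leq m^{1/2}$, and \eqref{eq key} follows from Lemma~\ref{lem resultant}. If $m\leq4$, then we use the trivial bound $N(m,v)\leq9n\,\#\cP(n,h)$, which gives $\log N(m,v)\ll\tau$ by Lemma~\ref{lem count}.

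Suppose that $8\leq m<M$, and put $b:=\lfloor v/g\rfloor$. Then $N(m,v)\leq4^gN(m,gb)$. For each $z\in\cC(m,gb)$, choose $P_z\in\cP(n,h)$ with at least $m$ roots in $B(z,r_b)$. For each power of two $k$ with $m\leq k\leq M$, let $b_k$ be the largest level $\ell\in[1,b]$ such that $P_z$ has at least $k$ roots in $B(z,r_\ell)$. If there is no such level, put $b_k:=0$. Thus
\begin{equation*}
b=b_m\geq b_{2m}\geq\dots\geq b_M\geq0.
\end{equation*}
We call this sequence the \textit{type} of $z$. For large $\tau$ there are at most $2^{(\log\tau)^2}$ types.

Fix a type which occurs, and let $N_k$ be the number of $b_k$-squares which contain a point of that type. We have $N_M\leq\max\{1,N(M,gb_M)\}$, so Lemma~\ref{lem resultant} gives
\begin{equation*}
\log N_M\ll M^{-3/2}\tau+\log\tau.
\end{equation*}
We claim that, for each power of two $k$ with $m\leq k<M$,
\begin{equation}\label{eq recursion}
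\log N_k\leq\log N_{2k}+2g+O\big(k^{-2}(\log k)^2\,\tau\log w\big).
\end{equation}
Put $a:=b_{2k}+1$. The points of the given type meet at most $4^gN_{2k}$ of the $a$-squares, which proves \eqref{eq recursion} when $b_k\leq a$. If $b_k>a$, then for each such point $z$ the polynomial $P_z$ has at least $k$ roots in $B(z,r_{b_k})$ and fewer than $2k$ roots in $B(z,r_a)$. Choose one such point in each of the $N_k$ squares, and apply Proposition~\ref{prop sumset} within each $a$-square. This gives \eqref{eq recursion}.

Summing \eqref{eq recursion} over $k$, and then taking all types into account, we obtain
\begin{equation*}
\log N(m,v)\ll m^{-3/2}\tau\log w+g\log M+(\log\tau)^2.
\end{equation*}
For large $\tau$, the last two terms are at most $M^{-3/2}\tau\leq m^{-3/2}\tau$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof (of Theorem~\ref{thm main})]
We begin with the upper bound in \eqref{eq main dim}. Let $\tau$ be large and let $m\leq\tau^{2/3}$ be a power of two. Then $\tau m^{-5/4}\geq\tau^{1/6}$, and so
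\begin{equation*}
\tau^{1/6}/8\leq w\tau m^{-5/4}/32\leq v_m\leq w\tau.
\end{equation*}
Proposition~\ref{prop key} gives $\log N(m,v_m)\ll m^{-5/4}\tau\log w$. Hence there is an absolute constant $C_0>0$ such that
\begin{equation*}
N(m,v_m)\leq2^{sv_m/2},\qquad\textrm{where}\quad s:=C_0\frac{\log w}{w}.
\end{equation*}
Each value of $\tau$ arises from at most $\tau$ pairs $(n,h)$. Therefore
\begin{equation*}
\sum_{\substack{(n,h)\\\tau\ \mathrm{large}}}\ \sum_{\substack{1\leq m\leq\tau^{2/3}\\m\ \mathrm{dyadic}}}N(m,v_m)\,2^{-sv_m}\leq\sum_{\tau\geq1}\tau^2\,2^{-s\tau^{1/6}/16}<\infty.
\end{equation*}
By Lemma~\ref{lem cluster}, every $z\in\cW(w)\cap Q_0$ with $|z|\geq1$ lies in one of the squares counted here for infinitely many $(n,h)$. By the Hausdorff--Cantelli lemma, these $z$ form a set of dimension at most $s$. As $s$ does not depend on $Q_0$, and $\cW(w)$ is invariant under inversion, we conclude that $\dim\cW(w)\leq s$.\medskip

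For the lower bound, fix $\sigma>2w$. By the Jarn\'ik--Besicovitch theorem (see \cite[Chapter 5]{Bugeaud}), the $x\in(-2,2)$ for which $|qx-p|<q^{-\sigma}$ has solutions $(p,q)\in\Z\times\N$ with $q$ arbitrarily large form a set of dimension $2/(\sigma+1)$. Given such $x$, $p$ and $q$, choose $z\in\T$ with $z+z^{-1}=x$. Put $P(t):=qt^2-pt+q$ and $h:=\lceil\log q\rceil+1$. Then $\|P\|_1\leq5q$, so $P\in\cP(2,h)$. For large $q$,
\begin{equation*}
|P(z)|=|qx-p|<(4q)^{-2w}\leq2^{-2wh}.
\end{equation*}
Thus $z\in\cW(w)$. The map $z\mapsto z+z^{-1}$ is Lipschitz on $\T$, so $\dim(\cW(w)\cap\T)\geq2/(\sigma+1)$. Letting $\sigma\to2w$ completes the proof of \eqref{eq main dim}.\medskip

Finally, let $\cE:=\{0\}\cup\bigcap_{w\geq4}\cW(w)$. By \eqref{eq main dim}, we have $\dim\cE=0$. If $z\notin\cE$, then $z\notin\cW(w)$ for some $w$. In particular, $z$ is transcendental, since any given nonzero integer polynomial lies in $\cP(n,h)$ for infinitely many $(n,h)$. The bound \eqref{eq main lb} holds with $C(z)=w+\big|\log|z|\big|$ for all but finitely many $(n,h)$. The remaining pairs involve finitely many polynomials, none of which vanishes at $z$, so they are covered by increasing $C(z)$.
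\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor group})]
Let $z\notin\cE$. By induction on $l$, a product of $l$ factors from $\{g_1^{\pm1},g_2^{\pm1}\}$ has the form
\begin{equation*}
\begin{pmatrix}z^k&z^{-l}P(z)\\0&1\end{pmatrix},\qquad|k|\leq l,\quad P\in\Z[t],\quad\deg P\leq2l,\quad\|P\|_1\leq l.
\end{equation*}
If it is not the identity, then $k\neq0$ or $P\neq0$. In the first case, apply \eqref{eq main lb} to $t^{l+k}-t^l\in\cP(2l,1)$. In the second, apply it to $P\in\cP(2l,1)$. In both cases some entry of the product differs from the corresponding entry of the identity by at least $(4^{C(z)}|z|)^{-l}$. Hence the pair is Diophantine.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABRS}
M.~Aka, E.~Breuillard, L.~Rosenzweig and N.~de Saxc\'e, \emph{Diophantine properties of nilpotent Lie groups}, Compos. Math. \textbf{151} (2015), 1157--1188.

\bibitem{Amou}
M.~Amou, \emph{On Sprind\v{z}uk's classification of transcendental numbers}, J. Reine Angew. Math. \textbf{470} (1996), 27--50.

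\bibitem{AB}
M.~Amou and Y.~Bugeaud, \emph{On integer polynomials with multiple roots}, Mathematika \textbf{54} (2007), 83--92.

\bibitem{BS}
A.~Baker and W.~M. Schmidt, \emph{Diophantine approximation and Hausdorff dimension}, Proc. London Math. Soc. (3) \textbf{21} (1970), 1--11.

\bibitem{Bernik}
V.~I. Bernik, \emph{Application of the Hausdorff dimension in the theory of Diophantine approximations} (Russian), Acta Arith. \textbf{42} (1983), 219--253.

\bibitem{BEK}
P.~Borwein, T.~Erd\'elyi and G.~K\'os, \emph{Littlewood-type problems on $[0,1]$}, Proc. London Math. Soc. (3) \textbf{79} (1999), 22--46.

\bibitem{Bourgain}
J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem{Bugeaud}
Y.~Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge Tracts in Mathematics, vol.~160, Cambridge University Press, 2004.

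\bibitem{Chudnovsky}
G.~V. Chudnovsky, \emph{Contributions to the theory of transcendental numbers}, Mathematical Surveys and Monographs, vol.~19, American Mathematical Society, 1984.

\bibitem{DH}
R.~Drogin and F.~Hern\'andez, \emph{Local limit theorems for random isometries of the plane}, preprint, arXiv:2601.16295.

\bibitem{ET}
P.~Erd\H{o}s and P.~Tur\'an, \emph{On the distribution of roots of polynomials}, Ann. of Math. (2) \textbf{51} (1950), 105--119.

\bibitem{GJS}
A.~Gamburd, D.~Jakobson and P.~Sarnak, \emph{Spectra of elements in the group ring of $SU(2)$}, J. Eur. Math. Soc. \textbf{1} (1999), 51--85.

\bibitem{Gelfond}
A.~O. Gelfond, \emph{Transcendental and algebraic numbers}, Dover, New York, 1960.

\bibitem{HS}
J.~Hickman and R.~Srivastava, \emph{Counting integral points near space curves: a Fourier analytic approach}, arXiv preprint, 2025.

\bibitem{KR}
V.~Kaloshin and I.~Rodnianski, \emph{Diophantine properties of elements of $SO(3)$}, Geom. Funct. Anal. \textbf{11} (2001), 953--970.

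\bibitem{Sprindzuk}
V.~G. Sprind\v{z}uk, \emph{Mahler's problem in metric number theory}, Translations of Mathematical Monographs, vol.~25, American Mathematical Society, 1969.

\bibitem{Varju}
P.~P. Varj\'u, \emph{Diophantine property in the group of affine transformations of the line}, Acta Sci. Math. (Szeged) \textbf{80} (2014), 447--458; arXiv:1211.3647.

\end{thebibliography}

\end{document}
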